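\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheoremstyle{Plain}{10pt}{7pt}{\slshape}{}{\bfseries}{}{.75em}{\thmnumber{{\normalfont(#2)}}\thmname{ #1}\thmnote{ {\normalfont(#3)}}}
\newtheoremstyle{Def}{10pt}{7pt}{}{}{\bfseries}{}{.75em}{\thmnumber{{\normalfont(#2)}}\thmname{ #1}}
\theoremstyle{Plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{Def}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\kk}{\mathcal{K}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\mgbar}{\overline{M}_g}
\newcommand{\eps}{\varepsilon}

\title{Lefschetz pencils and rational curves in moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

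\begin{document}
\maketitle

\begin{abstract}
We show that every closed simply connected symplectic four-manifold has a blow-up with a cyclic branched cover which is a projective surface. The cover comes from a Lefschetz fibration: a multiple of the associated sphere in the moduli space of stable curves is isotopic to a rational curve. We also prove that every Lefschetz fibration of genus at least three, over any base, becomes holomorphic after fibre sum with a holomorphic one.
\end{abstract}

\section{Statements of results}

We list the main results first, leaving definitions and history to the next section. A genus $g$ Lefschetz fibration over $S^2$ determines a sphere in $\mgbar$. Smith \cite{Smith} tried to tell symplectic four-manifolds from K\"ahler surfaces by intersecting these spheres with divisors, and found that in high degree they look homologically like rational curves. For suitable pencils much more is true.

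\begin{Thm}\label{main}
Let $X$ be a closed simply connected symplectic four-manifold. For infinitely many $g$ there are a blow-up $\tilde X$ of $X$, a compatible Lefschetz fibration $f\colon\tilde X\to S^2$ of genus $g$, and an integer $r\geq1$, such that the pull-back of $f$ by $z\mapsto z^r$ is holomorphic.
\end{Thm}

\begin{Cor}\label{cover}
Every closed simply connected symplectic four-manifold has a blow-up with a cyclic cover, branched along two disjoint symplectic surfaces, which is symplectic deformation equivalent to a projective surface.
\end{Cor}

\noindent Thus, up to blowing up and deformation, every such manifold is the quotient of a projective surface by a finite cyclic group of symplectomorphisms. Some hypothesis on $\pi_1(X)$ is needed: the pull-back has the same first Betti number as $X$, so (\ref{main}) fails when $b_1(X)$ is odd.

Behind the theorem is a numerical criterion. Write $\delta$ and $\lambda$ for the degrees of the boundary and Hodge classes on the sphere.

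\begin{Thm}\label{criterion}
Let $g$ be sufficiently large. Suppose a genus $g$ Lefschetz fibration over $S^2$ has irreducible fibres, has monodromy group the whole mapping class group, and satisfies $|\delta/\lambda-6|\leq g^{-1/3}$. Then its pull-back by $z\mapsto z^r$ is holomorphic for some $r\geq 1$.
\end{Thm}

\noindent If a second summand is allowed, no hypotheses are required.

\begin{Thm}\label{stable}
Let $Y\to B$ be any Lefschetz fibration of genus $g\geq3$ over a closed oriented surface. There is a holomorphic Lefschetz fibration $W\to\pp^1$ of genus $g$, with irreducible fibres, such that the fibre sum $Y\#W$ is holomorphic. The complex structure on $B$ may be prescribed.
\end{Thm}

\noindent In particular every closed symplectic four-manifold becomes projective after blowing up, deforming, and taking one symplectic sum with a projective surface. Auroux proved the analogue of (\ref{stable}) in genus two, over the sphere \cite{AurouxTwo}. To our knowledge the general case was open in every higher genus.

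\section{Introduction}

Donaldson's theorem \cite{Donaldson} describes symplectic four-manifolds by Lefschetz pencils, and so suggests measuring their distance from K\"ahler geometry by the failure of the pencils to be holomorphic. Smith \cite{Smith} used the hyperelliptic divisor in $\overline M_3$ to exhibit a non-holomorphic pencil, but showed that the divisors then known give no obstruction in high degree. In the positive direction, Siebert and Tian proved that genus two fibrations with irreducible fibres and transitive monodromy are holomorphic \cite{ST}. Auroux's stable result in genus two \cite{AurouxTwo} has a hyperelliptic counterpart, coming from work of Kharlamov and Kulikov \cite{KK}. In general genus there is a classification up to fibre sum \cite{AurouxStable,EHKT}, but it does not say whether the stabilised fibrations are holomorphic.

There are reasons to expect that they are not. For large $g$ the space $\mgbar$ is of general type, so rational curves are scarce. Moreover Bakker and Grushevsky \cite{BG} have shown that the slope of its effective cone tends to zero. Hence, for large $g$, the spheres of (\ref{main}) do meet some effective divisors negatively. The rational curves we construct lie inside all such divisors. They lie in small unirational subvarieties of $\mgbar$ which nonetheless carry the whole mapping class group as monodromy.

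We fix conventions. A Lefschetz fibration $Y\to B$ has at most one critical point in each fibre and no trivial vanishing cycles. It is \emph{holomorphic} if it is isomorphic, by orientation-preserving diffeomorphisms of $Y$ and $B$, to a holomorphic one. Let $\delta_0$ count the irreducible singular fibres and $\delta_i$, for $1\leq i\leq g/2$, those with components of genera $i$ and $g-i$. Put
\[
\delta=\textstyle\sum_i\delta_i,\qquad \lambda=\tfrac14(\sigma(Y)+\delta).
\]
The integer $\lambda$ is the degree of the Hodge class \cite{SmithHodge}, and in the holomorphic case $12\lambda=K_{Y/B}^2+\delta$. These numbers add under fibre sum. We call $\delta/\lambda$ the \emph{slope}.

A symplectic form is \emph{compatible} with a fibration, or with a pencil of irreducible curves, if the fibres are symplectic and the form tames the local complex structures at critical points and base-points. Gompf \cite{Gompf1,Gompf2} showed that compatible forms make up one deformation class. He also showed that an almost complex structure which makes the projection pseudoholomorphic, and is standard at those points, is tamed by one of them. We work with symplectic forms up to deformation, so we may take them to be integral.

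\begin{Thm}[Donaldson \cite{Donaldson}; Smith {\cite[(3.10)]{Smith}}]\label{exist}
A closed integral symplectic four-manifold $(X,\omega)$ has, for arbitrarily large $k$, a compatible Lefschetz pencil whose fibres are irreducible and dual to $k[\omega]$.
\end{Thm}

\begin{Defn}
A Lefschetz fibration over $S^2$ is \emph{full} if its fibres are irreducible and its monodromy group is the whole mapping class group $\Mod_g$.
\end{Defn}

\noindent Conjugating a positive relation by an element of its own monodromy group is a Hurwitz equivalence \cite{AurouxStable}. So fibre sum with a full fibration $R$ does not depend on the gluing. The sum $rR$ of $r$ copies is the pull-back of $R$ by $z\mapsto z^r$, with $0$ and $\infty$ regular values. It is holomorphic if $R$ is.

\begin{Thm}[Auroux \cite{AurouxStable}; Endo--Hasegawa--Kamada--Tanaka \cite{EHKT}]\label{class}
Let $Y,Y'$ be Lefschetz fibrations of genus $g\geq3$ over the same base, with the same $\lambda$ and the same $\delta_i$ for all $i\geq0$. If $R$ is full of genus $g$, then $Y\#pR\cong Y'\#pR$ for all large $p$.
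\end{Thm}

\noindent In \cite{EHKT} this is proved for any $R$ over $S^2$ with irreducible fibres whose vanishing cycles include a Humphries system of $2g+1$ curves. If $R$ is full then $(2g+1)R$ has this property, since we may conjugate the summands separately.

\begin{Cor}\label{proportional}
Two full fibrations $R,R'$ of the same genus $g\geq 3$ and the same slope have isomorphic multiples.
\end{Cor}

\begin{proof}
Passing to multiples, assume that $\lambda$ and $\delta$ agree. For large $p$ we have $R'\#pR\cong(p+1)R$ and $R\#pR'\cong(p+1)R'$. Applying each isomorphism $p$ times gives $2pR\cong pR\#pR'\cong2pR'$.
\end{proof}

We use the classical theory of dual varieties \cite{Lamotke}. Suppose a linear system of curves of positive genus embeds a smooth surface. Its singular members form an irreducible hypersurface, and those with worse than a single node have codimension at least two. A general pencil carries the monodromy of the whole system, and its vanishing cycles are all conjugate. If the surface is projective and simply connected, they span the homology of the curve and so are non-separating.

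The next lemma is an elementary case of the smoothing of combs \cite{KMM}.

\begin{Lem}\label{attach}
Let $\kk$ be a holomorphic vector bundle on a curve $B$ whose fibres are linear systems on a smooth family of surfaces. Let a section $P$ cut out a Lefschetz fibration $Y$ with smooth fibre at $t_0$. Let $Q$ be a meromorphic section whose only pole is a simple one at $t_0$. Suppose that $P(t_0)$ and the residue of $Q$ span a Lefschetz pencil, with fibration $R$. Then for small $\eps\ne0$ the section $P+\eps Q$ of $\kk(t_0)$ cuts out a fibre sum $Y\#R$.
\end{Lem}

\begin{proof}
Outside a small disc about $t_0$ the section is a small perturbation of $P$. In the coordinate $s=(t-t_0)/\eps$ it converges, on any large disc, to the pencil $P(t_0)+s^{-1}\mathrm{Res}\,Q$. Over the annulus in between, all the curves are close to the smooth curve $P(t_0)$.
\end{proof}

\noindent By (\ref{proportional}), to prove (\ref{main}) we need a full fibration on a blow-up of $X$, and a full holomorphic fibration of exactly the same genus and slope. The first is built in Sections 3 and 4, and the second in Section 5. Section 6 proves (\ref{stable}).

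\section{Dehn twists on triple covers}

This section contains the group theory. Building a surface one band at a time follows the assemblages of Calderon and Salter \cite{CS}. Trading simple connectivity for large monodromy is modelled on the work of Banerjee and Salter \cite{BS} on algebraic surfaces. We do not use their results.

Let $C$ be a closed oriented surface and $\Gamma\subset\Mod(C)$ a subgroup. Call a simple closed curve \emph{good} if its Dehn twist lies in $\Gamma$. The group $\Gamma$ permutes the good curves. Call a compact connected subsurface \emph{saturated} if every mapping class supported in it lies in $\Gamma$.

\begin{Lem}\label{band}
Let $S$ be saturated, of genus at least two. Let $c$ be a good curve which meets $S$ in a single arc, not separating $S$. Then the union $S'$ of $S$ and a neighbourhood of $c$ is saturated.
\end{Lem}

\begin{proof}
The surface $S'$ is $S$ with one band added; let $\alpha$ be the co-core. Curves missing $\alpha$ are good. A non-separating curve of $S'$ crossing $\alpha$ once meets $S$ in a non-separating arc. By the classification of surfaces it is the image of $c$ under a mapping class of $S$, so it is good too.

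These curves generate $\Mod(S')$. Indeed, place the boundary components of $S'$ in a row along one handle. The standard non-separating generators \cite[Corollary 4.16]{FM} meet this handle in meridians lying between the boundary components, and in one longitude. Up to homeomorphism, $\alpha$ either joins two adjacent boundary components or runs once round the handle parallel to a meridian. It therefore meets each generator at most once.
\end{proof}

Now let $\pi\colon C\to F$ be a cyclic triple cover. Label each branch point by its local monodromy $\pm1\in\zz/3$. By an \emph{arc} in $F$ we mean an embedded arc joining two branch points and missing the others. Its preimage is a theta graph, which contains three simple closed curves. Call the arc \emph{good} if all three are good.

\begin{Lem}\label{disc}
Let $a_1,\dots,a_k$, with $k\geq2$, be good arcs whose union is an embedded interval, with $a_i$ joining $x_{i-1}$ to $x_i$. Suppose that $x_1$ and $x_2$ have the same label and $x_0$ has the opposite label. Then the preimage of a regular neighbourhood of the interval is saturated.
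\end{Lem}

\begin{proof}
Let $u_j$ and $v_j$, for $j\in\zz/3$, be the lifts of two consecutive arcs. Number them so that they occur in the cyclic order $u_1,v_1,u_2,v_2,u_3,v_3$ at their common vertex. Put $U_j=u_j\cup u_{j+1}$ and $V_j=v_j\cup v_{j+1}$. Then $V_j$ crosses $U_j$ and $U_{j+1}$ once each, and can be made disjoint from $U_{j+2}$.

Apply this to $a_1,a_2$. A neighbourhood of $a_1$ has preimage a pair of pants, bounded by the $U_j$. A neighbourhood of $a_2$ has preimage a one-holed torus, in which $V_1$ and $V_2$ cross once. A neighbourhood of $a_1\cup a_2$ has preimage $S$ of genus two with one boundary component.

The curves $V_1,V_2,U_2$ cross pairwise once, and can be drawn so as to bound a small triangle on the edge $v_2$. Hence, for one choice of sign, $V_2'=T_{U_2}^{\pm1}(V_2)$ is disjoint from $V_1$ after isotopy. So $U_1,V_1,U_2,V_2',U_3$ is a chain of five good curves in $S$. The complement of such a chain in $S$ is a disc and an annulus, so the chain is unique up to homeomorphism. It is the Humphries generating set for $\Mod(S)$ \cite{FM}. Thus $S$ is saturated.

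To pass from $a_{i-1}$ to $a_i$, add bands along the curves $V_1$ and then $V_2$ lying over $a_i$. Each meets the previous subsurface in one arc. That arc is non-separating, because one of the curves $U_j$ crosses it once. Apply (\ref{band}).
\end{proof}

For the global statement, let $D_0,\dots,D_{n-1}\subset F$ be disjoint discs, with $n\geq3$. Suppose $D_0$ contains a branch point $q$ labelled $-1$ and one labelled $+1$. Suppose each other disc contains three points labelled $+1$. Suppose the cover is unbranched and trivial over $F^\circ=F\setminus\bigcup\operatorname{int}D_i$, and let $F_1$ be one sheet over $F^\circ$. A braid of the points labelled $+1$ in $F\setminus\{q\}$ has a total homology class in $H_1(F;\zz)$. We call it \emph{null} if this class vanishes.

\begin{Prop}\label{generate}
Suppose that
\begin{enumerate}
\item[(a)] every arc is good;
\item[(b)] all lifts to $C$ of null braids, including the deck transformations, lie in $\Gamma$;
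\item[(c)] there are non-separating simple closed curves $c_j\subset F^\circ$, normally generating $\pi_1(F)$, whose lifts to $F_1$ are good.
\end{enumerate}
Then $\Gamma=\Mod(C)$.
\end{Prop}

\begin{proof}
By (a) and (\ref{disc}), any disc which contains $D_0\cup D_1$, and has no branch point on its boundary, has saturated preimage. Let $y$ be the boundary circle of $F_1$ over $\partial D_1$; it is good.

Put $F^+=F^\circ\cup D_1$, with base point in $D_1$. Pushing $D_1$ round a loop in $F^+$ defines a mapping class of $F^\circ$, up to twists about $\partial D_1$. Let it act on the sheet $F_1$ alone. The loops whose pushes lie in $\Gamma$ form a subgroup $\Lambda\subset\pi_1(F^+)$. We show in three steps that $\Lambda=\pi_1(F^+)$.

First, $\Lambda$ contains the kernel $K$ of $\pi_1(F^+)\to\pi_1(F)$. This kernel is generated by the conjugates of the loops $\partial D_i$, for $i\neq1$. Each conjugate is represented by $\partial D_i$ with an \emph{embedded} tail to $D_1$, because conjugation is induced by a diffeomorphism which pushes the base point. The discs $D_0,D_1,D_i$ and the tail lie in a common disc. Its preimage is saturated and supports the push.

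Second, $\Lambda$ contains a loop freely homotopic to each $c_j$. Since $c_j$ is non-separating, there is a disc $D'\supset D_0\cup D_1$ missing $c_j$ and the other discs. There is also an arc $a$ from $D_1$ to $D_2$ which leaves $D_1$ and $D'$ once, enters $D_2$ once, misses the other discs, and crosses $c_j$ once. Let $x\subset\pi^{-1}(a)$ be a closed curve containing the lift of $a$ through $F_1$. It meets $\pi^{-1}(D')$ in one arc, which joins different boundary components, so we may add a band along $x$. The lift of $c_j$ to $F_1$ cuts across this band once, so we may add a second band along it. By (\ref{band}) the resulting subsurface is saturated. It supports the push along $c_j$, with $a$ as tail.

Third, $\Lambda/K$ is normal in $\pi_1(F)$. Given $\gamma\in\pi_1(F)$, push $D_1$ round $\gamma$, and then push $D_2$ round a loop of the opposite homology class. The resulting diffeomorphism $\phi$ represents a null braid. By (b), its lift acting as $\phi$ on each of the three sheets lies in $\Gamma$. This lift conjugates the push along $\eta$ to the push along $\phi_*\eta$, so $\phi_*\Lambda=\Lambda$. On $\pi_1(F)$ the map $\phi_*$ is conjugation by $\gamma^{\pm1}$. Together with (c), this gives $\Lambda=\pi_1(F^+)$.

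Finally, let $D$ be a disc containing all the $D_i$, and write $F$ as the union of $D$, some disjoint bands, and a disc. Choose an arc $a\subset D$ from $D_1$ to $D_2$, and a curve $x\subset\pi^{-1}(a)$ crossing $y$ once. For each band, choose an embedded loop in $F^+$ which runs once over that band, stays otherwise in $D$, and misses $a$ outside $D_1$. The push along this loop takes $x$ to a good curve. That curve runs once over the lift of the band to $F_1$, lies otherwise in $\pi^{-1}(D)$, and still crosses $y$ once. So (\ref{band}) adds the lifted band to the saturated surface $\pi^{-1}(D)$. Deck transformations supply the curves needed on the other two sheets. We obtain a saturated subsurface whose complement consists of three discs, and so $\Gamma=\Mod(C)$.
\end{proof}

\section{Tripling a pencil}

We now construct full fibrations on blow-ups of $X$. The construction is a variant of degree doubling \cite{Smith,AK}. We triple the fibre class and impose one double point. The double point matters: without it, a root of the adjoint class could give an invariant higher spin structure on the fibre.

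\begin{Prop}\label{triple}
Let $X$ be closed, simply connected and symplectic. Let $f_0$ be a compatible pencil on $X$ with irreducible fibres of genus $h$ and with $n\geq h+10$ base-points. Then $X$ blown up at $9n-3$ points has a compatible full Lefschetz fibration of genus $g=3h+3n-3$.
\end{Prop}

\begin{proof}
\emph{A linear system.} Let $F$ be the fibre of $f_0$ over $0$, assumed smooth. Give it any complex structure and fix $q\in F$. Let $N$ be a general line bundle of degree $n$ on $F$. Then $N$ and $N(-q)$ are base-point free, and $\deg N^2\geq2h+20$. Let $w$ be the tautological section on the total space of $N$, and consider the polynomials
\begin{gather*}
\sigma_0w^3+\sigma_1w^2+\sigma_2w+\sigma_3,\\
\sigma_0\in\cc,\quad\sigma_1\in H^0(N),\quad\sigma_2\in H^0(N^2(-q)),\quad\sigma_3\in H^0(N^3(-2q)).
\end{gather*}
They have a double point at $(q,0)$. Blow this point up, to get a surface $U$ with exceptional curve $E$. We obtain a linear system on $U$ whose members with $\sigma_0\neq0$ are compact, of self-intersection $9n-4$.

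This system embeds $U$. Away from the fibre over $q$, the terms $\sigma_2w+\sigma_3$ already show this. If $z$ is a local coordinate at $q$, the equations in the two charts of the blow-up are
\begin{align*}
&\sigma_0zw'^3+\sigma_1w'^2+(\sigma_2/z)w'+\sigma_3/z^2 &&(w'=w/z),\\
&\sigma_0w+\sigma_1+(\sigma_2/z)z'+(\sigma_3/z^2)z'^2 &&(z'=z/w),
\end{align*}
and these separate points and tangents. Note that the system restricts onto $H^0(E,\oo(2))$.

Choose $\beta\in H^0(N)$ with simple zeros, one of them at $q$. Let $D_0\ni q$ and $D_1,\dots,D_{n-1}$ be small discs about the zeros, and define $F^\circ$ as before. With $\zeta=e^{2\pi i/3}$, consider the path of members
\[
P_s=(sw-\beta)(w-\zeta\beta)(w-\zeta^2\beta),\qquad0\leq s\leq1.
\]
Over $F^\circ$ each has three distinct roots, one of them being $\infty$ when $s=0$. So all members in a small connected neighbourhood $\Omega$ of the path have a \emph{distinguished sheet} over $F^\circ$, which continues the root $\beta/s$.

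Take a general pencil, spanned by $P$ with $\sigma_0=1$ and by a member $Q=\beta'w^2+\tau_2w+\tau_3$ close to $P_0$. Then $\beta'$ has one simple zero in each $D_i$. The map $\Phi=P/Q$ has $9n-4$ transverse base-points in $U$, none of them on $E$. It has finitely many critical points, all non-degenerate, with distinct finite critical values.

\emph{Gluing into $X$.} Identify $F$ with itself so that the base-points of $f_0$ become the zeros of $\beta'$, and so that the given local complex coordinates there are holomorphic. Choose a tubular projection onto $F$ which is a coordinate projection near the base-points. The formula $w=f_0\beta'$ identifies a neighbourhood of $F$ in $X$ with a disc bundle $\{|w|\leq2r_0\}\subset N$, on which $f_0=w/\beta'$. Now rescale $\Phi$:
\[
\Phi_\eps(w)=\eps\,\Phi(w/\eps)=\frac{w^3+\eps\sigma_1w^2+\eps^2\sigma_2w+\eps^3\sigma_3}{\beta'w^2+\eps\tau_2w+\eps^2\tau_3}.
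\]
On $\{r_0\leq|w|\leq2r_0\}$ the function $1/\Phi_\eps$ converges smoothly, as $\eps\to0$, to the submersion $\beta'/w$. Define $f$ to be $\Phi_\eps$ where $|w|\leq r_0$ and $f_0$ outside the disc bundle. In between, interpolate the reciprocals with a cut-off function. For small $\eps$ this creates no new critical points. Blowing up $(q,0)$ and the base-points of $\Phi_\eps$ gives a Lefschetz fibration $f\colon\tilde X\to S^2$.

Choose an almost complex structure on $X$ which makes $f_0$ pseudoholomorphic, equals that of $N$ on the disc bundle, and is standard at the critical points. Choose a compatible symplectic form taming it. The fibres of $f$ are pseudoholomorphic outside the interpolation region, and $C^1$-close to pseudoholomorphic curves inside it. So $f$ is compatible with a blow-up form.

\emph{The monodromy.} Let $\Gamma$ be the monodromy group of $f$. Choose $T$ much larger than the critical values of $\Phi$, and then $\eps$ small. Over $|t|\leq2\eps T$, the fibres of $f$ are rescalings of the members $P-(t/\eps)Q$. Hence $\Gamma$ contains the monodromy of the whole family of smooth members with $\sigma_0=1$.

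Next remove fixed small polydiscs $\{|\beta'|<\rho,\ |w|<\rho\}$ about the base-points of $f_0$. On the rest of the region $|f_0|\geq\eps T$, the map $f$ is a small perturbation of $f_0$. Indeed, in the disc bundle we have $\Phi_\eps/f_0=1+O(T^{-1}\rho^{-2})$ where $|\beta'|\geq\rho$, and $1/\Phi_\eps=1/f_0+O(\eps)$ where $|w|\geq\rho$. So the fibres of $f$ over $|t|\geq2\eps T$ contain copies of the fibres of $f_0$ with the polydiscs removed. When $|t|=2\eps T$ the fibre lies in $\Omega$, and over $F^\circ$ this copy is the distinguished sheet.

It follows that the vanishing cycles $c_j\subset F^\circ$ of $f_0$, lifted to the distinguished sheet, are vanishing cycles of $f$. They are non-separating. They normally generate $\pi_1(F)$, because $X$ is simply connected.

The smooth members in $\Omega$ form a connected set. We may therefore move the reference fibre, keeping track of the distinguished sheet, to the curve
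\[
C=\{w^3=\beta^3+\eta\sigma\},\qquad\sigma\in H^0(N^3(-2q))\ \text{general},\quad\eta\ \text{small}.
\]
Its cusp at $(q,0)$ is resolved in $U$. It is a cyclic triple cover of $F$ of exactly the form considered in (\ref{generate}). It has $3n-1$ branch points, so its genus is $3h+3n-3$. We have just verified condition (c).

For (b), consider the Abel--Jacobi map from the space of configurations of $3n-2$ points in $F\setminus\{q\}$ to $\mathrm{Pic}^{3n-2}(F)$. It is smooth, and every fibre is a non-empty Zariski open subset of a projective space. By Nori's lemma \cite[Lemma 1.5]{Nori}, for a smooth surjection of smooth connected varieties with connected fibres, the fundamental group of a general fibre maps onto the kernel of the induced map on $\pi_1$; compare \cite{DL}. Here the kernel is the group of null braids, and the fibre over $N^3(-2q)$ is general. So every null braid is realised by a loop of smooth curves $w^3=\tau$. Rotating $\tau$ by a unit scalar realises the deck transformations. This proves (b).

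There are two types of arc, according to whether $q$ is an endpoint. Braids act transitively on each type. So do null braids, since we can correct the homology class by moving a third point in the complement of the arc. By (b), it suffices to find one good arc of each type.

Let two simple zeros of $\tau$ collide. The curve acquires a cusp $w^3=z^2$, which $\sigma_2$ and $\sigma_3$ deform versally. So $\Gamma$ contains the mapping class group of the Milnor fibre. This is the one-holed torus lying over the short arc between the two zeros, and that arc is good.

Now let a simple zero collide with $q$. Locally $\tau=z^2(z-p)$, and the curve is $z(1-w'^3)=p$. At $p=0$ it contains $E$ and has three nodes on $E$. They can be smoothed independently, since the system restricts onto $H^0(E,\oo(2))$. Their vanishing cycles are the three curves over the arc from $q$ to $p$, so that arc is good. This proves (a), and (\ref{generate}) gives $\Gamma=\Mod_g$.

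It remains to see that the fibres are irreducible. The lifts of the $c_j$ are non-separating. The vanishing cycles of $\Phi$ are all conjugate to one coming from the cusp, which is non-separating.
\end{proof}

\begin{Lem}\label{slopeX}
Apply (\ref{triple}) to the pencils of (\ref{exist}). As $k\to\infty$, the hypothesis $n\geq h+10$ holds, and the resulting fibrations have $\delta/\lambda=6+O(g^{-1/2})$.
\end{Lem}

\begin{proof}
We have $n=k^2[\omega]^2$ and $2h-2=n+kK_X\cdot[\omega]$, so $n/h\to2$. Put $\chi=\frac14(e(X)+\sigma(X))$. Then $\delta=e(X)+9n-3+4(g-1)$ and $\lambda=\chi+g-1$. Therefore
\[
\delta-6\lambda=e(X)-6\chi-1-3kK_X\cdot[\omega].
\]
This is $O(k)$, while $g$ and $\lambda$ have order $k^2$.
\end{proof}

\section{Rational curves of slope near six}

The genus and slope of the fibrations just constructed are dictated by $X$. To match them we need holomorphic fibrations in which both can be chosen independently. We use curves on $\pp^1\times\pp^1$ with many nodes. The number of nodes adjusts the genus, and the speed at which they move adjusts the slope.

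\begin{Prop}\label{rational}
For all large $g$, every rational number within $g^{-1/3}$ of $6$ is the slope of a full holomorphic Lefschetz fibration of genus $g$.
\end{Prop}

Put $b=\lfloor g^{1/3}\rfloor$. Choose $\nu$ with $b^2/100\leq\nu<b^2/100+b$ such that $b-1$ divides $g+\nu$. Define $a$ by
\[
g=(a-1)(b-1)-\nu,
\]
so that $a\sim b^2$. Fix general points $x_1,\dots,x_\nu\in\pp^1$. For $y\in(\pp^1)^\nu$, let $S_y$ be the blow-up of $\pp^1\times\pp^1$ at the points $(x_j,y_j)$. Let $K_y$ be the space of forms of bidegree $(a,b)$ singular at these points.

For large $g$ we have $4(\nu+2)\leq a$ and $b\geq12$. Interpolating first in $x$ and then in $y$, we see that forms of bidegree $(a,b)$ have independent $3$-jets at these $\nu$ points and any two others. So $K_y$ has constant dimension and is very ample on $S_y$, for every $y$. Its smooth members have genus $g$, and its vanishing cycles are non-separating.

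\begin{Lem}\label{nodal}
For general $y$, the monodromy group of $K_y$ is $\Mod_g$.
\end{Lem}

\begin{proof}
We use the following theorem of Cr\'etois and Lang \cite{CL}; see also \cite{Salter}. An ample linear system on a smooth projective toric surface has monodromy group $\Mod_g$, provided the adjoint class is indivisible and its polygon is two-dimensional.

Let $\mathcal W$ be the space of irreducible nodal curves of bidegree $(a,b)$ with exactly $\nu$ nodes, whose $x$-coordinates are distinct. It is open in a projective bundle over the space of positions of the nodes. Let $G$ be the monodromy group of the normalisations over $\mathcal W$. The projection to the positions is a fibre bundle over a Zariski open set, so the monodromy group of a general $K_y$ is normal in $G$. That group contains a non-separating twist, and such a twist normally generates $\Mod_g$. It is therefore enough to show that $G=\Mod_g$.

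By Gauss's theorem on triangular numbers, we can write $\nu=\sum_{i=1}^4\binom{\mu_i}2$ with all $\mu_i\geq1$ and $\mu_4=2$. For large $g$ we have $\mu_i<b/4$. The curves of bidegree $(a,b)$ with multiplicities $\mu_i$ at the four torus-fixed points form an ample system of genus $g$ on the toric blow-up. The adjoint polygon is two-dimensional. The adjoint class has degree one on the fourth exceptional curve, so it is indivisible. Hence this system has monodromy group $\Mod_g$.

Its general members give immersions into $\pp^1\times\pp^1$, with ordinary multiple points and no vertical branches at those points. The normal bundle of such an immersion has degree $2g-2+2(a+b)$, and $\sum\mu_i<2(a+b)$. So the space of immersions is smooth there, and the branches through the multiple points can be displaced independently. A general displacement gives a curve of $\mathcal W$. Thus the toric family lies in a smooth connected variety, of which a dense Zariski open subset parametrises curves of $\mathcal W$. The fundamental group of this subset surjects onto that of the variety, so $G=\Mod_g$.
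\end{proof}

\begin{proof}[Proof of (\ref{rational})]
Choose general maps $y_j\colon\pp^1\to\pp^1$ of degree $\ell\geq0$. The surfaces $S_{y(t)}$ form a threefold $\mathcal S\to\pp^1$, which is the blow-up of $(\pp^1)^3$ along $\nu$ disjoint sections. The spaces $K_{y(t)}$ form a vector bundle $\kk$ on $\pp^1$.

A form $P$ is singular at $(x_j,y_j)$ exactly when $(y-y_j)^2$ divides $P(x_j,y)$ and $y-y_j$ divides $\partial_xP(x_j,y)$. These $2\nu$ forms in $y$ can be prescribed independently. Hence $\kk$ is the sum of a trivial bundle and
\[
\big(\oo(-2\ell)^{\oplus(b-1)}\oplus\oo(-\ell)^{\oplus b}\big)^{\oplus\nu}.
\]
In particular $\kk(m)$ is globally generated for $m\geq2\ell$. A general section then cuts out a smooth surface $Y\subset\mathcal S$ by Bertini's theorem, and avoids the members with worse than one node. So $Y\to\pp^1$ is a holomorphic Lefschetz fibration with irreducible fibres. If $m>2\ell$, then by (\ref{attach}) we can choose $Y$ to have a general pencil in a general $K_y$ as a fibre summand. By (\ref{nodal}), it is then full.

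We compute its invariants. By adjunction, the Hodge bundle is the twist by $\oo(m)$ of the bundle of forms of bidegree $(a-2,b-2)$ vanishing at the moving points. Splitting it as above gives
\[
\lambda=gm-\nu(b-2)\ell.
\]
Let $L$ and $A$ be the classes of tridegrees $(a,b,m)$ and $(a-2,b-2,m)$ on $(\pp^1)^3$, and let $E_j$ be the exceptional divisors. Then $E_j^3=-2\ell$, $L\cdot E_j^2=-(m+b\ell)$ and $A\cdot E_j^2=-(m+(b-2)\ell)$. Hence
\begin{align*}
K_{Y/\pp^1}^2&=(A-\textstyle\sum E_j)^2\,(L-2\textstyle\sum E_j)\\
&=2m(3ab-4a-4b+4)-\nu\big(5m+(5b-12)\ell\big).
\end{align*}
Since $\delta-6\lambda=6\lambda-K_{Y/\pp^1}^2$, putting $\tau=\ell/m$ we find
\[
\frac\delta\lambda-6=\frac{2a+2b-2-\nu-\nu b\tau}{g-\nu(b-2)\tau}.
\]
At $\tau=0$ the right side is asymptotic to $1.99\,g^{-1/3}$. At $\tau=1/3$ it tends to $-1/299$. It is a M\"obius function of $\tau$ with rational coefficients and no pole on $[0,1/3]$. So it takes every rational value in between at a rational $\tau\in[0,1/3]$, and for such $\tau$ we have $m>2\ell$.
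\end{proof}

\begin{proof}[Proofs of (\ref{criterion}), (\ref{main}) and (\ref{cover})]
Let $R$ be as in (\ref{criterion}). By (\ref{rational}) there is a full holomorphic $R'$ of the same genus and slope. By (\ref{proportional}), $rR\cong r'R'$ for some $r,r'\geq1$, and $r'R'$ is holomorphic. This proves (\ref{criterion}).

By (\ref{triple}) and (\ref{slopeX}), the criterion applies to fibrations of arbitrarily large genus on blow-ups of $X$. This proves (\ref{main}).

The total space of $rR$ is the $r$-fold cyclic cover of $\tilde X$ branched along two smooth fibres. Pull back the symplectic form of $\tilde X$, and add the pull-back of a rotation-invariant area form on the new base. The result is a symplectic form, invariant under the deck group and compatible with the fibration. It is therefore deformation equivalent to a K\"ahler form on the projective surface $r'R'$. This proves (\ref{cover}).
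\end{proof}

\begin{Rmk}
If $\pi_1(X)$ is finite, we may apply (\ref{cover}) to the universal cover. For arbitrary $X$, the fibrations obtained by blowing up the pencils of (\ref{exist}) also have slope $6+O(g^{-1/2})$. A twisted fibre sum of $2g+1$ copies of one of them can be made full, and has the same slope. So by (\ref{criterion}), every closed symplectic four-manifold has a blow-up, finitely many copies of which sum to a projective surface. We do not know which manifolds with infinite fundamental group satisfy (\ref{main}), and our proof gives no bound on $r$.
\end{Rmk}

\section{Trigonal curves and fibre sums}

To prove (\ref{stable}) we must match all the invariants exactly, including the numbers of reducible fibres, in every genus $g\geq3$. We do this inside the closure of the trigonal locus.

Recall from \cite{Miranda,CE} that a Gorenstein triple cover of a smooth variety is given by a rank two bundle $E$ and a nowhere vanishing section $\eta$ of $\mathrm{Sym}^3E\otimes\det E^{-1}$. The cover is the divisor of $\eta$ in $\pp(E)$, and its structure sheaf pushes forward to $\oo\oplus E^\vee$. A cover of $\pp^1$ has arithmetic genus $g$ when $\deg E=g+2$.

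Let $E_0=\oo(k)\oplus\oo(k')$ be the balanced bundle of this degree, with $k'-k\in\{0,1\}$. The corresponding curves are
\[
a_0y^3+a_1y^2+a_2y+a_3=0,
\]
where the polynomials $a_i(x)$ have degrees $2k-k',\,k,\,k',\,2k'-k$. They form a very ample system on $\pp(E_0)$. Let $R$ be the fibration of a general pencil.

\begin{Lem}\label{trigonal}
The fibration $R$ is full.
\end{Lem}

\begin{proof}
The curve $a_0y^3+a_3=0$ is a cyclic triple cover of $\pp^1$. The zeros of $a_0$ and those of $a_3$ have opposite labels, and $\deg a_0\geq1$, $\deg a_3\geq3$. We can make two zeros collide along any arc. If they have the same label, we get a versally deformed cusp. Otherwise the curve acquires a fibre of $\pp(E_0)$ as a component, with three nodes on it which can be smoothed independently. As in Section 4, every arc is good. Apply (\ref{disc}) to a chain through all the branch points. The complement of the resulting saturated subsurface consists of discs, so the monodromy group is $\Mod_g$. The fibres are irreducible since $\pp(E_0)$ is simply connected.
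\end{proof}

\paragraph{Local models.}
A \emph{local model} is a family $(E,\eta)$ of triple covers of $\pp^1$ over a disc with coordinate $t$, such that for $t\neq0$ the curve is smooth and the bundle is balanced. Over the punctured disc, $E$ is isomorphic to the pull-back of $E_0$, since the punctured disc is Stein and its vector bundles are trivial. We fix such an isomorphism as part of the model. We use three kinds of model.

\smallskip
$(M_j)$, for $j=k,k+1$. Let $E$ be the kernel of a surjection from the pull-back of $E_0$ onto the sheaf $\oo(j)$ on the central fibre. On that fibre $E$ is balanced, except when $k=k'$ and $j=k+1$. In that case it is $\oo(k-1)\oplus\oo(k+1)$, and $k\geq3$. In all cases $\mathrm{Sym}^3E\otimes\det E^{-1}$ has summands of non-negative degree there. So we can choose $\eta$ with smooth central curve.

\smallskip
$(H)$. The central curve is a smooth hyperelliptic curve of genus $g$ with a copy of $\pp^1$ attached at a general point. The two components have degrees $2$ and $1$ over $\pp^1$. Near the node the family is $v^2=u^2+t$. The total space is smooth and the rational component is a $(-1)$-curve. Contracting it leaves a smooth fibre.

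\smallskip
$(A_i)$, for $1\leq i\leq g/2$. Take a simply branched triple cover of genus $g-i$. At one ramification point, replace the local ring $\cc\{\sqrt u\}$ by $\cc\{u,u^i\sqrt u\}$. This gives the central curve. Near its singular point the family is
\[
v^2=u^{2i+1}+t^{4i+2}.
\]
Blow up $(t,u,v)$ with weights $(1,2,2i+1)$. The exceptional curve is smooth of genus $i$, and misses the singular points of the weighted projective plane. So the new total space is smooth. Its central fibre is reduced, with components of genera $i$ and $g-i$ meeting transversely at one point. This is a reducible Lefschetz fibre of type $i$.

\smallskip
In the last two cases, the indicated modifications still work if the equations are changed by terms of high order in $t$. We use this freedom to check that the models exist. Over a small disc about each of its branch points, the central cover is the union of a trivial sheet and a curve $v^2=p(u)$, with $p$ monic. Varying the polynomials $p$ independently gives a deformation of the whole cover, over a smooth base. A dense open subset of this base maps openly to the Hurwitz space of simply branched triple covers. That space is irreducible and its general bundle is balanced. So a general high-order perturbation of the required arc in the base has smooth curves and balanced bundles for small $t\neq0$.

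\paragraph{Global models.}
Let $B$ be a closed Riemann surface, and assign local models to finitely many points of $B$. Glue their bundles to the pull-back of $E_0$. This gives a holomorphic, hence algebraic, bundle $E$ on $B\times\pp^1$. Let $\kk$ be the push-forward to $B$ of $\mathrm{Sym}^3E\otimes\det E^{-1}$. Twisting $E$ by a line bundle from $B$ twists $\kk$ by the same line bundle.

After a twist of large degree, $\kk$ has sections which agree with the local models to any prescribed order. Moreover, the subsheaf of sections vanishing to that order is globally generated. A general section with the prescribed jets therefore cuts out a surface which, away from the assigned fibres, is smooth and has only smooth or irreducible one-nodal fibres. Performing the modifications in $(H)$ and $(A_i)$ gives a holomorphic Lefschetz fibration over $B$. We call it a \emph{global model}. Its reducible fibres are exactly those coming from the $(A_i)$.

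If $Y'$ is a global model, then so is $Y'\#R$. To see this, apply (\ref{attach}) with $Q$ vanishing to high order at the assigned points. The modifications there can then be made simultaneously for all small $\eps$.

\begin{Lem}\label{lattice}
Modulo the vector $(\lambda,\delta)(R)=(g,7g+6)$, inserting one further local model of type $(M_k)$, $(M_{k+1})$ or $(H)$ changes $(\lambda,\delta)$ by a fixed vector. These three vectors generate $\zz^2$.
\end{Lem}

\begin{proof}
Write $c_1(E)=(g+2)[B\times pt]+d\,[pt\times\pp^1]$, and let $s$ be the number of models of type $(H)$. Suppose first that there are none of type $(A_i)$. The Hodge bundle is the push-forward of $E\otimes\oo_{\pp^1}(-2)$, so Grothendieck--Riemann--Roch gives $\lambda=(g+1)d-c_2(E)$.

The surface has class $3\xi-c_1(E)$ in $\pp(E)$, where $\xi$ is the tautological class. Its relative canonical class is $\xi-2[B\times pt]$, which has square $4gd-3c_2(E)$ on the surface. Contracting the $(-1)$-curves adds $s$ to this. Therefore
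\[
\lambda=(g+1)d-c_2(E),\qquad\delta=(8g+12)d-9c_2(E)-s.
\]
Each model of type $(A_i)$ adds to these formulae a correction which depends only on the singularity being resolved.

The linear map $(d,c_2,s)\mapsto(\lambda,\delta)$ above sends $\zz^3$ onto $\zz^2$. A twist of degree one changes $(d,c_2,s)$ by $(2,g+2,0)$, which has image $(g,7g+6)$. Before twisting, inserting $(M_j)$ changes $(d,c_2,s)$ by $(-1,\,j-g-2,\,0)$. Inserting $(H)$ changes it by a fixed vector with last entry $1$. These three vectors generate $\zz^3$.
\end{proof}

\begin{proof}[Proof of (\ref{stable})]
Fix a complex structure on $B$. Take a global model $Y_0\to B$ with $\delta_i(Y)$ local models of type $(A_i)$, for each $i\geq1$. By (\ref{lattice}), the difference $(\lambda,\delta)(Y)-(\lambda,\delta)(Y_0)$ is an integer combination of the three vectors.

Insert the local models with positive coefficients into $Y_0$, to obtain a global model $Y'\to B$. Use those with negative coefficients to build a global model $W'\to\pp^1$, whose fibres are irreducible. Then $Y\#W'$ and $Y'$ have the same $\delta_i$ for $i\geq1$, and the same $(\lambda,\delta)$ modulo $(\lambda,\delta)(R)$. After adding copies of $R$ to $Y'$ or to $W'$, all their invariants agree.

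By (\ref{class}) and (\ref{trigonal}),
\[
Y\,\#\,(W'\#pR)\ \cong\ Y'\#pR
\]
for large $p$. Both $W=W'\#pR$ and $Y'\#pR$ are global models, and hence are holomorphic.
\end{proof}

\begin{Rmk}
In genus three, with irreducible fibres, the formulae above give $9\lambda-\delta=s$. This is the intersection number with the hyperelliptic divisor. Smith's non-holomorphic pencil \cite{Smith} has $9\lambda-\delta<0$. Summing it with copies of $R$, for which $9\lambda-\delta=0$, never makes it holomorphic: the sum is not hyperelliptic and still meets the divisor negatively. So the models of type $(H)$ in $W$ cannot be dispensed with.
\end{Rmk}

\end{document}
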